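\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[bookmarks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\opH}{\operatorname{H}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\cU}{\mathcal U}
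\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}

\begin{document}

\title[Finite Chevalley Groups as Quantized Frobenius Kernels]
{\bf Finite Chevalley Groups as Quantized Frobenius Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple, simply connected algebraic group in characteristic $p$, and let $q=p^r$. At generic weights, the representation theories of the finite group $G(\mathbb F_q)$ and of the Frobenius kernel $G_r$ have long been known to agree numerically. In this paper the former is constructed from the latter. For modules with generic central character, and in a range of degrees that can be taken linear in $p$, the Yoneda algebra over $G(\mathbb F_q)$ is identified with the $G$-invariants in the tensor product, over the Harish-Chandra center, of the Yoneda algebra over $G_r$ and the universal enveloping algebra. This describes the generic part of the module category of $G(\mathbb F_q)$ for every root system and every $r$. It is also shown that for $n\geq4$ and large $p$ the group algebra of $SL_n(\mathbb F_p)$ has no positive grading, even at generic weights. Hence the classical numerical agreement does not come from an equivalence with $G_1T$-modules.
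\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $k$ of characteristic $p$, split over $\mathbb F_p$, and let $q=p^r$. The finite group $G(\mathbb F_q)$ and the Frobenius kernel $G_r$ intersect trivially in $G$. Nevertheless they have the same simple modules, and at generic weights much more agrees. This is true of the projective modules and their multiplicities, by work of Humphreys, Chastkofsky and Jantzen (cf.\ \cite{Ch,Jan1,Hu}), and of first extension groups, by work of Andersen \cite{A}. In these comparisons the torus $T$ is adjoined to $G_r$. The relationship between the two module categories, and between their cohomology theories, is a basic problem in the subject \cite[1.1]{N}. The lack of a direct functor between them is pointed out in \cite{N} and at the start of \cite{BNP3}.

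We give such a link for generic central characters. Let $\cU$ be the universal enveloping algebra of $\fg=\operatorname{Lie}G$, and let $\cZ=\cU^G$. Suppose that $M$ and $N$ are $G$-modules and that
$$\sum u_i\otimes f_i\in\cU\otimes\Hom_{G_r}(M,N)^{(-r)}$$
is $G$-invariant. Since the $r$th Frobenius morphism is the identity on $G(\mathbb F_q)$, the linear map $\sum u_if_i:M\to N$ commutes with $G(\mathbb F_q)$. This construction extends to higher degrees. Our main result (Theorem \ref{T:main}) states that it gives an isomorphism
\begin{equation}\label{E:main}
\big(\cU\otimes_{\cZ}\Ext^m_{G_r}(M,N)^{(-r)}\big)^G\ \xrightarrow{\ \sim\ }\ \Ext^m_{G(\mathbb F_q)}(M,N),
\end{equation}
natural in $M$ and $N$ and compatible with Yoneda products. The hypotheses are that $M$ and $N$ have the same generalized central character, that this character is isolated (Definition \ref{D:isolated}), and that $m$ and the weights satisfy the explicit bound (\ref{E:admissible}). The modules need not be simple, and $r$ is arbitrary.

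For comparison, Frobenius reciprocity gives
$$\big(k[G/T]\otimes\Ext^m_{G_r}(M,N)^{(-r)}\big)^G\cong\Ext^m_{G_rT}(M,N).$$
So one passes from $G_rT$ to $G(\mathbb F_q)$ by replacing the functions on the coadjoint orbit $G/T$ with the enveloping algebra. The parameter of this quantization is the action of $\cZ$ on the modules themselves, including its nilpotent part.

\subsection{}
Cline, Parshall, Scott and van der Kallen \cite{CPSvdK} showed that the cohomology of $G(\mathbb F_q)$ in a fixed module is rational cohomology once $r$ is large. Bendel, Nakano and Pillen \cite{BNP3} improved the bounds, and Parshall, Scott and Stewart \cite{PSS} made them uniform for simple modules. For arbitrary $r$, Bendel, Nakano and Pillen \cite{BNP1,BNP2} related $G(\mathbb F_q)$-extensions to sums of $G$-extensions by studying $\ind_{G(\mathbb F_q)}^Gk$. Their method is one of our two ingredients. The other is a modular version of the positive answer to Kostant's problem at generic central characters. Its characteristic zero models are in \cite{PRV,BG,Jo}; see \cite{BR} for Harish-Chandra bimodules in characteristic $p$. Algebras of the form $(\cU\otimes\End E)^G$ were studied by Kirillov \cite{Ki} under the name of quantum family algebras.

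Much less has been published about the group algebra itself. Its basic algebra is known for $SL_2$ \cite{Ko,Ne}. Generic projective modules and lattices for $GL_2$ and $GL_3$ have been analyzed in connection with Serre weights \cite{LMS,LLHLM}.

Here is an outline. Section 2 treats the enveloping algebra, Section 3 contains the cohomological estimates, and Section 4 proves (\ref{E:main}). Section 5 gives three applications. Generic $G(\mathbb F_q)$-modules are identified with modules over an algebra built from $\cU$ and a projective $G_r$-module (Theorem \ref{T:Morita}). Extensions between generic simple modules are identified with rational extensions, even when $q=p$ (Theorem \ref{T:rational}). The lattice of $G(\mathbb F_q)$-submodules of a generic Weyl module is identified with the submodule lattice of a $G$-module (Corollary \ref{C:lattice}).

In Section 6 we use the exact form of (\ref{E:main}) to show that the finite group really differs from $G_1T$. For $n\geq4$ and large $p$, the endomorphism algebra of the sum of two suitable generic projective $SL_n(\mathbb F_p)$-modules has no positive grading (Theorem \ref{T:grading}). In particular, $kSL_n(\mathbb F_p)$ is not Morita equivalent to the graded algebra of its radical filtration. The regular blocks of $G_1T$, in contrast, are Koszul for large $p$ \cite{AJS}.

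Our results do not apply to the central character of the trivial module, for which (\ref{E:main}) is false (Example \ref{X:trivial}).

\subsection{Notation}
Unexplained conventions are those of \cite{Jan}.
\begin{enumerate}
\item $T$: a split maximal torus, with roots $\Phi$, Weyl group $W$, longest element $w_0$, half-sum of positive roots $\rho$ and Coxeter number $h$. \emph{We always assume that $p>h$ and $p\geq5$.}
\item $\Gamma=G(\mathbb F_q)$, where $q=p^r$; $F$: the Frobenius morphism.
\item $X(T)\supset X(T)_+\supset X_r(T)$: the weights, the dominant weights and the $q$-restricted weights; $\nu^\star=-w_0\nu$.
\item $w\cdot\la=w(\la+\rho)-\rho$; $W_p$: the affine Weyl group. A weight is \emph{regular} if it lies in an open alcove.
\item $H^0(\la)$, $V(\la)$, $L(\la)$: the induced, Weyl and simple modules; $\chi(\la)$: the Weyl character, defined for all $\la\in X(T)$; $\St_r=L((q-1)\rho)$.
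\item $M^{(r)}$: the space $M$ with $G$ acting through $F^r$. Thus $M^{(r)}=M$ as $\Gamma$-modules. The inverse operation is written $M^{(-r)}$.
\item $E^m(M,N)=\Ext^m_{G_r}(M,N)^{(-r)}$.
\item $|\nu|=\max_{\al\in\Phi}\langle\nu,\al^\vee\rangle$: a $W$-invariant norm. One has $|\rho|=h-1$, $|\al|\leq3$ for $\al\in\Phi$, and $|\nu|\leq|\ga|$ for dominant weights $\nu\leq\ga$.
\item $|M|$: the largest norm of a weight of a finite dimensional module $M$.
\item $d$: an integer with $0\leq d\leq p-h$. A finite dimensional $G$-module $E$ is \emph{small} if $|E|\leq d$. Its dominant weights then lie in the lowest alcove, so $E$ is semisimple and has a good filtration.
\item $\cU$: the universal enveloping algebra of $\fg$, with the adjoint action of $G$; $\cZ=\cU^G$.
\end{enumerate}

\section{The Enveloping Algebra}

\subsection{Central characters}
We use three standard facts, valid under our assumption on $p$ (cf.\ \cite{KW}, \cite[\S3]{BMR}, \cite{AJ}, \cite[\S\S7--8]{Jan2}).
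\begin{itemize}
\item[(U1)] The Harish-Chandra map identifies $\cZ$ with the polynomial ring $k[(\operatorname{Lie}T)^*]^W$. An element $z$ acts on a highest weight module of weight $\la$ by $z(\la+\rho)$. We write $\fm_\la$ for the kernel of this character, and set $\cU_\la=\cU/\fm_\la\cU$.
\item[(U2)] The algebra $\cU$ has a good filtration and is free over $\cZ$. For the Poincar\'e--Birkhoff--Witt filtration, $\gr\cU_\la$ is the reduced coordinate ring of the nilpotent cone $\cN=G\cdot(\mathfrak b^+)^\perp\subset\fg^*$. Here $\mathfrak b^+$ is the positive Borel subalgebra.
\item[(U3)] The module $k[\cN]$ has a good filtration in which $H^0(\nu)$ occurs $\dim H^0(\nu)^T$ times.
\end{itemize}
Write $\la\sim\mu$ if $\fm_\la=\fm_\mu$, that is, if $\mu\in W\cdot\la+pX(T)$. Let $\cC_\la$ be the category of finite dimensional $G$-modules killed by a power of $\fm_\la$. Every finite dimensional $G$-module is a direct sum of components in these categories, and $\pr_\la$ denotes the projection to $\cC_\la$.

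The algebra $\cZ$ acts by natural endomorphisms on $G$-modules and on $G_r$-modules. Its actions on an $\Ext$ group through the two arguments therefore agree, and Yoneda products are $\cZ$-bilinear.

\begin{lemma}\label{L:flat}
Let $E$ be a small module, and let $Y$ be a finite dimensional $\cZ$-module killed by a power of $\fm_\la$. Then
$$(E\otimes\cU)^G\otimes_\cZ Y\cong(E\otimes\cU\otimes_\cZ Y)^G.$$
This space depends exactly on $Y$ and has dimension $\dim E^T\cdot\dim Y$.
\end{lemma}

\begin{proof}
Take a finite projective resolution of $Y$ over $\cZ$ and tensor it with $E\otimes\cU$. By (U2), the result is a finite resolution of $E\otimes\cU\otimes_\cZ Y$ by modules with good filtrations. These have no higher $G$-cohomology, so the resolution stays exact after taking invariants. This proves the isomorphism and shows that $\operatorname{Tor}_1^\cZ((E\otimes\cU)^G,Y)=0$, which gives exactness. The dimension formula now reduces to the case $Y=\cZ/\fm_\la$, where it follows from (U2) and (U3).
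\end{proof}

For a small module $S$, set $A_S=\Hom_G(S,\cU)$. By the lemma, $A_S/\fm_\la^jA_S$ is free of rank $\dim S^T$ over $\cZ/\fm_\la^j$ for every $j\geq1$.

\subsection{Isolated weights}\label{SS:isolated}
The following is our genericity condition.

\begin{definition}\label{D:isolated}
A weight $\la$ is \emph{$d$-isolated} if $\la+\nu\not\sim\la$ for all $\nu\in X(T)$ with $0<|\nu|\leq d$.
\end{definition}

The condition depends only on $\fm_\la$, because the norm is $W$-invariant. Taking $\nu=-j\al$ shows that a $d$-isolated weight satisfies
\begin{equation}\label{E:walls}
\langle\la+\rho,\al^\vee\rangle\not\equiv j\pmod p\qquad\text{for }\al\in\Phi\text{ and }0<|j|\leq d/3.
\end{equation}

A weight that is not $d$-isolated satisfies $(w-1)(\la+\rho)\equiv\nu$ modulo $pX(T)$ for some $w\neq1$ and some $\nu$ with $|\nu|\leq d$. So for fixed $\Phi$ and $d$, a proportion $1-O(1/p)$ of the classes in $X(T)/pX(T)$ are regular and $d$-isolated. One can also let $d$ grow linearly with $p$. To do so, take $\la$ close to $px$, where $x\in X(T)\otimes\mathbb R$ has trivial stabilizer in $W\ltimes X(T)$. Singular weights can be isolated too; for example, $-\rho$ always is.

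\subsection{Tensor products with small modules}
For a small module $S$ and a $G$-module $N$, there is a natural $G$-homomorphism
$$\kappa_N:A_S\otimes_\cZ N\to\Hom_k(S,N)=S^*\otimes N,\qquad\kappa_N(\phi\otimes v)(s)=\phi(s)v.$$

\begin{proposition}\label{P:Kostant}
Let $\la$ be $d$-isolated, $S$ be small and $N\in\cC_\la$. Then $\kappa_N$ is an isomorphism onto $\pr_\la(S^*\otimes N)$.
\end{proposition}

\begin{proof}
The source lies in $\cC_\la$, and hence so does the image. We first compare characters. For $\mu\sim\la$, Brauer's formula reads
$$\ch S^*\cdot\chi(\mu)=\sum_\nu\dim S^*_\nu\,\chi(\mu+\nu).$$
Only the term $\nu=0$ belongs to $\fm_\la$. The character of $N$ is an integral combination of such $\chi(\mu)$, so $\pr_\la(S^*\otimes N)$ has character $\dim S^T\cdot\ch N$. The source has the same character. It remains to prove that $\kappa_N$ is injective.

Both sides are exact in $N$, so we may take $N=L(\mu)$ with $\mu\sim\la$. By Lemma \ref{L:flat} the source is then $\Hom_G(S,\cU_\la)\otimes L(\mu)$. We must show that a $G$-homomorphism $\phi:S\to\cU_\la$ with $\phi(S)L(\mu)=0$ is zero.

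Consider the Verma module $\mathcal M(\mu)=\cU\otimes_{U(\mathfrak b^+)}\mu$, with its $X(T)$-grading and its generator $v_\mu$. The submodule $\phi(S)\mathcal M(\mu)$ is a graded quotient of $S\otimes\mathcal M(\mu)$ and is killed by $\fm_\la$. The module $S\otimes\mathcal M(\mu)$ has a filtration with factors $\mathcal M(\mu+\nu)$, where $\nu$ runs over the weights of $S$. Again only the factors with $\nu=0$ belong to $\fm_\la$. Hence $\phi(S)\mathcal M(\mu)$ is generated by its $\mu$-weight space, and so it is either $0$ or $\mathcal M(\mu)$. It is killed by the non-zero map $\mathcal M(\mu)\to L(\mu)$. Therefore $\phi(S)v_\mu=0$.

Suppose that $\phi\neq0$, and let $j$ be minimal such that $\phi(S)$ lies in filtration degree $j$. By (U2), $\phi$ induces a non-zero $G$-homomorphism $\bar\phi:S\to k[\cN]_j$. Since $\gr\mathcal M(\mu)=k[(\mathfrak b^+)^\perp]$, the functions in $\bar\phi(S)$ vanish on $(\mathfrak b^+)^\perp$. They form a $G$-stable space, so they vanish on $\cN$. This is a contradiction, because $k[\cN]$ is reduced.
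\end{proof}

\section{$G_r$- and $G(\mathbb F_q)$-cohomology}

\subsection{Weight estimates}
The results of this section are variants of those in \cite{BNP1,BNP2} and \cite[\S\S4, 6]{BNP3}. We include proofs because the maps involved will matter.

For a finite dimensional $G$-module $H$, the $T$-equivariant spectral sequence \cite[I.9.14]{Jan} shows that each weight of $\opH^j(G_r,H)$ is a weight of some
$$H\otimes\bigotimes_{i=1}^rS^{a_i}(\fg^*)^{(i)}\otimes\bigotimes_{i=0}^{r-1}\Lambda^{b_i}(\fg^*)^{(i)},\qquad2\sum a_i+\sum b_i=j.$$
Each unit of degree adds at most $3q/2\leq2(q-1)$ to the norm. Thus
\begin{equation}\label{E:weights}
q\,\big|\opH^j(G_r,H)^{(-r)}\big|\leq|H|+2j(q-1).
\end{equation}

Let $M$ and $N$ be finite dimensional $G$-modules and let $m\geq0$. We call the triple $(M,N,m)$ \emph{admissible} if
\begin{equation}\label{E:admissible}
2m+\frac{|M|+|N|}{q-1}\leq d.
\end{equation}
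For $q$-restricted simple modules this holds whenever $2(m+h-1)\leq d$.

\begin{lemma}\label{L:edge}
Let $(M,N,m)$ be admissible. Then $E^j(M,N)$ is small for $j\leq m$. If $Y$ is a $G$-module with a good filtration, then restriction to $G_r$ gives an isomorphism
$$\Ext^m_G(M,Y^{(r)}\otimes N)\cong(Y\otimes E^m(M,N))^G.$$
\end{lemma}

\begin{proof}
The first assertion follows from (\ref{E:weights}). Consider the Lyndon--Hochschild--Serre spectral sequence
$$\opH^i(G,Y\otimes E^j(M,N))\Rightarrow\Ext_G^{i+j}(M,Y^{(r)}\otimes N).$$
The terms with $i>0$ and $j\leq m$ vanish, since their coefficients have good filtrations. The edge map in degree $m$ is therefore an isomorphism.
\end{proof}

\subsection{Passing to the finite group}
For a finite dimensional $G$-module $S$, the pairing $S^{(r)}\otimes S^*\to k$ is $\Gamma$-invariant. Restriction to $\Gamma$, followed by this pairing, defines a map
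$$\Psi_S:\Ext^m_G(M,S^{(r)}\otimes S^*\otimes N)\to\Ext^m_\Gamma(M,N).$$
From now on, sums over $S$ run over the simple small modules.

\begin{proposition}\label{P:BNP}
If $(M,N,m)$ is admissible, then the maps $\Psi_S$ give an isomorphism
$$\bigoplus_S\Ext^m_G(M,S^{(r)}\otimes S^*\otimes N)\cong\Ext^m_\Gamma(M,N).$$
\end{proposition}

\begin{proof}
Let $I=\ind_\Gamma^Gk=k[G/\Gamma]$. Since $G/\Gamma$ is affine, restriction followed by evaluation at $1$ identifies $\Ext^m_G(M,I\otimes N)$ with $\Ext^m_\Gamma(M,N)$.

The Lang map $g\mapsto gF^r(g)^{-1}$ identifies $I$ with $k[G]$, on which $G$ acts by twisted conjugation. The filtration of $k[G]$ in \cite[II.4.20]{Jan} therefore gives a filtration of $I$ with factors $H^0(\nu)^{(r)}\otimes H^0(\nu^\star)$, one for each dominant $\nu$ (cf.\ \cite[2.4]{BNP2}). The dominant weights with $|\nu|\leq d$ form a saturated set. The corresponding submodule of $I$ is the space $\bigoplus_SS^{(r)}\otimes S^*$ of matrix coefficients of small modules, and evaluation at $1$ restricts to the pairings on it. It therefore suffices to prove that
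$$\Ext^i_G\big(M,H^0(\nu)^{(r)}\otimes H^0(\nu^\star)\otimes N\big)=0\qquad\text{for }i\leq m\text{ and }|\nu|>d.$$

Suppose that this group is non-zero. By the Lyndon--Hochschild--Serre spectral sequence, there are $j\leq m$ and a composition factor $L(\ga)$ of $E^j(M,H^0(\nu^\star)\otimes N)$ with $\Ext^\bullet_G(V(\nu^\star),L(\ga))\neq0$. Then $\nu^\star\leq\ga$ by \cite[II.6.20]{Jan}, and (\ref{E:weights}) gives
$$q|\nu|\leq q|\ga|\leq|M|+|N|+|\nu|+2m(q-1).$$
By (\ref{E:admissible}) this forces $|\nu|\leq d$, a contradiction.
\end{proof}

\section{The Comparison Theorem}

\subsection{}
For a $G$-module $N$, the action map $a_N:\cU\otimes N\to N$ is a $G$-homomorphism. Let $(M,N,m)$ be admissible. By Lemma \ref{L:edge}, an element $x$ of $(\cU\otimes E^m(M,N))^G$ can be regarded as an element of $\Ext^m_G(M,\cU^{(r)}\otimes N)$. Since $\cU^{(r)}=\cU$ over $\Gamma$, we may set
$$\Theta(x)=a_N\circ x|_\Gamma\in\Ext^m_\Gamma(M,N).$$
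For $m=0$ this is the map $\sum u_i\otimes f_i\mapsto\sum u_if_i$ of the introduction. Products will be formed by the rule $(u'\otimes f')(u\otimes f)=u'u\otimes f'f$.

\begin{theorem}\label{T:main}
Let $\la$ be $d$-isolated, where $d\leq p-h$, and let $M,N\in\cC_\la$. Assume that $(M,N,m)$ is admissible.
\begin{itemize}
\item[(a)] The map $\Theta$ induces an isomorphism, natural in $M$ and $N$,
$$\big(\cU\otimes_\cZ\Ext^m_{G_r}(M,N)^{(-r)}\big)^G\cong\Ext^m_{G(\mathbb F_q)}(M,N).$$
\item[(b)] One has $\Theta(x'x)=\Theta(x')\Theta(x)$ whenever the triples belonging to $x$, $x'$ and $x'x$ are admissible.
\item[(c)] $\dim\Ext^m_{G(\mathbb F_q)}(M,N)=\dim\Ext^m_{G_rT}(M,N)$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) The module $E=E^m(M,N)$ is small, so $E=\bigoplus_SS^*\otimes Y_S$, where
$$Y_S=(S\otimes E)^G=\Ext^m_G(M,S^{(r)}\otimes N).$$
Each $Y_S$ is killed by a power of $\fm_\la$. By Lemma \ref{L:flat},
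$$(\cU\otimes E)^G=\bigoplus_SA_S\otimes Y_S\qquad\text{and}\qquad(\cU\otimes_\cZ E)^G=\bigoplus_SA_S\otimes_\cZ Y_S.$$
For $\phi\in A_S$ and $y\in Y_S$, the class $\Theta(\phi\otimes y)$ is the composite of $y|_\Gamma$ with
\begin{equation}\label{E:action}
S\otimes N\to N,\qquad s\otimes v\mapsto\phi(s)v.
\end{equation}
This expression is $\cZ$-balanced, so $\Theta$ factors through $(\cU\otimes_\cZ E)^G$.

Now consider the isomorphisms
\begin{align*}
A_S\otimes_\cZ Y_S&\cong\Ext^m_G\big(M,S^{(r)}\otimes(A_S\otimes_\cZ N)\big)\\
&\cong\Ext^m_G\big(M,S^{(r)}\otimes\pr_\la(S^*\otimes N)\big)\\
&\cong\Ext^m_G(M,S^{(r)}\otimes S^*\otimes N).
\end{align*}
The first holds because $A_S$ is free of finite rank modulo each power of $\fm_\la$. The second is induced by $\kappa_N$ (Proposition \ref{P:Kostant}). The third holds because $M\in\cC_\la$ and $\fg$ acts trivially on $S^{(r)}$.

The map $s\otimes v\mapsto s\otimes\kappa_N(\phi\otimes v)$, followed by the pairing of $S$ with $S^*$, is exactly (\ref{E:action}). So on $A_S\otimes_\cZ Y_S$ the map $\Theta$ is the composite of these isomorphisms with $\Psi_S$. The assertion now follows from Proposition \ref{P:BNP}.

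(b) Let $x\in\Ext^i_G(M,\cU^{(r)}\otimes N)$ and $x'\in\Ext^j_G(N,\cU^{(r)}\otimes N')$. Restriction to $G_r$ shows that $x'x$ is represented by $(1\otimes x')\circ x$, followed by the map $u\otimes u'\otimes v\mapsto u'u\otimes v$. The action maps form a natural transformation between exact functors on $G$-modules, so
$$x'\circ a_N=a_{\cU^{(r)}\otimes N'}\circ(1\otimes x').$$
Since $\fg$ acts trivially on $\cU^{(r)}$, the map $a_{\cU^{(r)}\otimes N'}$ sends $u\otimes u'\otimes v$ to $u'\otimes uv$. After restriction to $\Gamma$, both $\Theta(x')\Theta(x)$ and $\Theta(x'x)$ are thus the composite of $(1\otimes x')\circ x$ with $u\otimes u'\otimes v\mapsto u'uv$.

(c) By Lemma \ref{L:flat}, the space in (a) has dimension $\sum_S\dim S^T\cdot\dim Y_S=\dim E^T$. Finally, $E^T=\Ext^m_{G_rT}(M,N)$.
\end{proof}

Requiring a common central character is a mild restriction. If $M\in\cC_\la$ and $E$ is any finite dimensional $G$-module, then $M\otimes E^{(r)}$ lies in $\cC_\la$ and restricts to the $\Gamma$-module $M\otimes E$. In this way the theorem also covers the translates of $M$ to nearby central characters.

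\subsection{Examples}
We check the theorem in the smallest case, and then show that the hypothesis on $\la$ is needed.

\begin{example}
Let $G=SL_2$ and $q=p$, and write weights as integers. Let $a$ be a $d$-isolated weight with $0\leq a\leq p-2$ and $d\geq5$. Take $M=L(a)$ and $N=L(p-2-a)\otimes L(1)^{(1)}$. Then $E^1(M,N)=L(1)\otimes L(1)$, so $\Ext^1_\Gamma(M,N)$ has dimension $2$. Over $\Gamma$ one has $N=L(p-1-a)\oplus L(p-3-a)$, and these summands are the two neighbors of $L(a)$ in the Brauer tree.
\end{example}

\begin{example}\label{X:trivial}
Let $M=N=k$ and $q=p$. Then $E^2(k,k)\cong\fg^*$ \cite{AJ}, so the left side of (\ref{E:main}) is non-zero for $m=2$. On the other hand, $\opH^2(\Gamma,k)=0$ by \cite[\S7]{BNP3}.
\end{example}

\section{Rational Cohomology and Module Categories}

\subsection{Rational cohomology}
When $\cZ$ acts by a character, $\cU$ can be replaced by a matrix algebra. Note that every regular weight is equivalent under $\sim$ to a weight in the lowest alcove.

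\begin{theorem}\label{T:rational}
Let $\la$ be a $d$-isolated weight in the lowest alcove. Suppose that $\fm_\la$ kills $M$ and $N$, and that $(M,N,m)$ is admissible. Then there is a natural isomorphism, compatible with Yoneda products,
$$\Ext^m_{G(\mathbb F_q)}(M,N)\cong\Ext^m_G\big(M\otimes L(\la)^{(r)},N\otimes L(\la)^{(r)}\big).$$
In particular, if $\mu,\mu'\in X_r(T)$, $\mu\sim\mu'\sim\la$ and $2(m+h-1)\leq d$, then
$$\Ext^m_{G(\mathbb F_q)}(L(\mu),L(\mu'))\cong\Ext^m_G\big(L(\mu+q\la),L(\mu'+q\la)\big).$$
\end{theorem}

\begin{proof}
Put $L=L(\la)$. Apply $\Hom_G(L,-)$ to the isomorphism $\kappa_L$. This shows that the algebra map $\cU_\la\to\End_kL$ induces an isomorphism
\begin{equation}\label{E:matrix}
(\cU_\la\otimes E)^G\cong(\End_kL\otimes E)^G
\end{equation}
for every small module $E$. Take $E=E^m(M,N)$, which is killed by $\fm_\la$. The left side is $\Ext^m_\Gamma(M,N)$ by Theorem \ref{T:main}. Since $\End_kL$ has a good filtration, the right side is the stated $G$-extension group by Lemma \ref{L:edge}. All of these maps respect products. The last assertion follows from Steinberg's tensor product theorem.
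\end{proof}

\subsection{Module categories}\label{SS:Morita}
For the rest of this section, fix an integer $c\geq0$ with $4h+3c\leq d$, and a regular $d$-isolated weight $\la$. Let $\mathcal S_{\la,c}$ be the Serre subcategory of finite dimensional $\Gamma$-modules generated by the restrictions of all $M\in\cC_\la$ with $|M|\leq cq$. Its objects need not lift to $G$. Set
$$P_0=\pr_\la\Big(\St_r\otimes\bigoplus_{\mu\in X_r(T)}L(\mu)\Big),\qquad P=P_0\otimes\bigoplus_{\ga\in X(T)_+,\ |\ga|\leq c}L(\ga)^{(r)}.$$
These modules lie in $\cC_\la$ and are projective over both $G_r$ and $\Gamma$. Since $|P_0|\leq2(q-1)(h-1)$, the triple $(P,P,0)$ is admissible.

For $\mu\in X_r(T)$, the Weyl module $\St_r$ maps non-trivially to $L(\mu)\otimes L((q-1)\rho-\mu)$. By adjunction, $L(\mu)$ is a quotient of $P_0$ whenever $\mu\sim\la$. In particular, if $c\geq2h$, then $\mathcal S_{\la,c}$ contains the projective covers of all these simple $\Gamma$-modules.

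\begin{lemma}\label{L:semisimple}
Let $\mu\in X_r(T)$ with $\mu\sim\la$, and let $\ga\in X(T)_+$ with $|\ga|\leq c$. Then $L(\mu)\otimes L(\ga)$ is a direct sum of $q$-restricted simple $G$-modules.
\end{lemma}

\begin{proof}
By Steinberg's theorem it suffices to treat the case $r=1$. By regularity and (\ref{E:walls}), the weights $\mu+\nu$ with $|\nu|\leq c$ all lie in the alcove of $\mu$. They are therefore restricted and pairwise unlinked. By the translation principle \cite[II.7.17]{Jan}, we have $\ch L(\mu+\nu)=\sum_{w\in W_p}a_w\chi(w\cdot(\mu+\nu))$ with coefficients $a_w$ independent of $\nu$. Brauer's formula then gives
$$\ch(L(\mu)\otimes L(\ga))=\sum_\nu\dim L(\ga)_\nu\,\ch L(\mu+\nu).$$
The lemma follows from the linkage principle and the absence of self-extensions for $G$.
\end{proof}

\begin{theorem}\label{T:Morita}
There is an isomorphism of algebras
$$\End_{G(\mathbb F_q)}(P)\cong\big(\cU\otimes_\cZ\End_{G_r}(P)^{(-r)}\big)^G.$$
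The functor $\Hom_{G(\mathbb F_q)}(P,-)$ is an exact equivalence from $\mathcal S_{\la,c}$ onto a full subcategory of the right modules over this algebra, closed under submodules and quotients. If $M\in\cC_\la$ and $|M|\leq cq$, then it sends $M$ to $\big(\cU\otimes_\cZ\Hom_{G_r}(P,M)^{(-r)}\big)^G$.
\end{theorem}

\begin{proof}
The first and last assertions are cases of Theorem \ref{T:main}. A $G$-composition factor of such an $M$ has the form $L(\mu)\otimes L(\ga)^{(r)}$, with $\mu$ and $\ga$ as in Lemma \ref{L:semisimple}. It is a quotient of $P$, and by that lemma it is semisimple over $\Gamma$. Hence every simple object of $\mathcal S_{\la,c}$ is a quotient of the projective module $P$.

Let $B=\End_\Gamma(P)$. The functor $\Hom_\Gamma(P,-)$ identifies the category of right $B$-modules with the quotient of the category of $\Gamma$-modules by the Serre subcategory that it kills. No non-zero subquotient of an object of $\mathcal S_{\la,c}$ is killed. The functor is therefore fully faithful on $\mathcal S_{\la,c}$ and bijective on subobjects there.
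\end{proof}

\subsection{Submodule lattices}
The next result applies, for example, to $V(\mu)$ and $H^0(\mu)$ when $\mu\sim\la$ and $|\mu|\leq cq$.

\begin{corollary}\label{C:lattice}
Assume in addition that $\la$ lies in the lowest alcove. Let $M$ be a finite dimensional $G$-module with $\fm_\la M=0$ and $|M|\leq cq$. Then the lattice of $G(\mathbb F_q)$-submodules of $M$ is isomorphic to the lattice of $G$-submodules of $M\otimes L(\la)^{(r)}$.
\end{corollary}

\begin{proof}
Put $L=L(\la)$, $\hat P=P\otimes L^{(r)}$ and $\hat M=M\otimes L^{(r)}$. Let $Y$ be a subquotient of a finite sum of copies of $\hat P$ and $\hat M$. Then
$$\Hom_G(\hat P,Y)=\Hom_G\big(L,\pr_\la E^0(P,Y)\big).$$
The module $E^0(P,Y)$ depends exactly on $Y$, and it is a subquotient of $E\otimes L$ for some small $E$. By Proposition \ref{P:Kostant}, its component in $\cC_\la$ is a direct sum of copies of $L$. So $\Hom_G(\hat P,-)$ is exact on such modules $Y$.

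By Lemma \ref{L:semisimple}, the modules $L(\ga)\otimes L$ with $|\ga|\leq c$ are semisimple. Hence every composition factor of $\hat M$ is a quotient of $\hat P$. It follows that the submodules of $\hat M$ correspond to the $\End_G(\hat P)$-submodules of $\Hom_G(\hat P,\hat M)$.

By Theorem \ref{T:Morita} and (\ref{E:matrix}), both $\Hom_\Gamma(P,M)$ and $\Hom_G(\hat P,\hat M)$ are identified with the space $(\cU_\la\otimes E^0(P,M))^G$. The algebra $(\cU\otimes E^0(P,P))^G$ maps onto both $\End_\Gamma(P)$ and $\End_G(\hat P)$, and the two resulting actions on this space agree. So the two lattices agree.
\end{proof}

\section{Gradings for $SL_n(\mathbb F_p)$}

\subsection{}
In this section $G=SL_n$ with $n\geq4$, $q=p$ and $d=2n+3\leq p-n$. A grading of a finite dimensional algebra is \emph{positive} if it lives in non-negative degrees and its degree zero part is semisimple.

Write $X(T)=\mathbb Z^n/\mathbb Z(1,\dots,1)$ and $\St=\St_1$, and let $V$ be the natural module, with weights $e_1,\dots,e_n$. For a weight $\eta$ with $|\eta|<p$, let $Q(\eta)$ be the translate of $\St$ to the linkage class of $(p-1)\rho+\eta$. It is a direct summand of the tensor product of $\St$ with a tilting module. So it is a tilting module, projective over $G_1$ and over $\Gamma$. By \cite[II.7.13]{Jan} and Brauer's formula,
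\begin{equation}\label{E:chQ}
\ch Q(\eta)=\sum_{\zeta\in W\eta}\chi((p-1)\rho+\zeta)=\ch\St\cdot\sum_{\zeta\in W\eta}e^\zeta.
\end{equation}
In particular, $|Q(\eta)|\leq(p-1)n$. The module $Q(\eta)\otimes V^{(1)}$ is also tilting, because $\St\otimes V^{(1)}$ is a simple induced module \cite[II.3.19]{Jan}. Its character is $\sum_{\zeta\in W\eta}\chi((p-1)\rho+pe_1+\zeta)$.

Fix a $d$-isolated weight $\la$ in the lowest alcove and put $\xi=\la+\rho$. By (\ref{E:walls}), we have $2\leq\xi_i-\xi_j\leq p-2$ for $i<j$. Thus each of $\xi$, $\xi+e_i$ and $\xi+pe_n$ has norm less than $p$ and entries that are distinct modulo $p$. We will study
$$P'=Q(\xi+e_n),\qquad P''=Q(\xi+pe_n),\qquad B_\la=\End_\Gamma(P'\oplus P'').$$

\subsection{The coinvariant algebra}
Let $C=\bigoplus C_i$ be the quotient of $k[x_1,\dots,x_n]$ by the ideal generated by the homogeneous symmetric polynomials of positive degree. It has dimension $n!$ and top degree $\ell=\binom n2$. Put $\Delta=\prod_{i<j}(x_i-x_j)$, and let $\int f$ be the constant term of $\Delta^{-1}\sum_w\sgn(w)wf$. The pairing $(f,g)\mapsto\int fg$ on $C$ is non-degenerate and pairs $C_i$ with $C_{\ell-i}$.

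The algebra $C$ is free over $k[x_n]/(x_n^n)$. So the ideals $J=(x_n)$ and $(x_n^{n-1})$ are the annihilators of each other, and $\dim C/J=(n-1)!$. Let $\varepsilon$ be the Euler derivation, which acts on $C_i$ by $i$.

\begin{lemma}\label{L:derivations}
\begin{itemize}
\item[(a)] A connected algebraic group of graded automorphisms of $C$ acts on $C_1$ by scalars.
\item[(b)] A derivation of $C$ of degree $1$ with image in $J$ is a scalar multiple of $x_n\varepsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
View $S^\bullet(C_1)$ as the ring of functions on the hyperplane $\sum x_i=0$, and put $s_j=\sum x_i^j$. We claim that a degree zero derivation $\partial$ of this ring is a multiple of $\varepsilon$ if
$$\partial s_2\in ks_2\qquad\text{and}\qquad\partial s_3\in ks_3+C_1s_2+kx_n^3.$$
After subtracting a multiple of $\varepsilon$, we may assume that $\partial s_2=0$. Then $\partial x_i=\sum_jA_{ij}x_j$ for a skew-symmetric matrix $A$ with row sums zero. At the point $e_i-e_j$, the functions $\partial s_3$, $s_3$ and $s_2$ take the values $-6A_{ij}$, $0$ and $2$, while $x_n^3$ takes the same value as $x_n$. Hence $A_{ij}=b_i-b_j$ for some scalars $b_i$. Since the row sums vanish and $p\nmid n$, the $b_i$ are equal. So $A=0$, which proves the claim.

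The claim shows that the Lie algebra of the group of graded automorphisms of $C$ is $k\varepsilon$. This gives (a). For (b), write the derivation on $C_1$ as $x_n\partial$ with $\partial$ linear. Then $x_n\partial s_j=0$ in $C$, so $\partial s_j\in(x_n^{n-1})$. As $n\geq4$, the claim applies to $\partial$.
\end{proof}

\subsection{The trace form}\label{SS:trace}
Every endomorphism of a projective $\Gamma$-module can be written as $\sum_{g\in\Gamma}g\phi g^{-1}$ with $\phi$ linear, and $\tr\phi$ depends only on the endomorphism. This defines the standard symmetrizing form $\tau$ on projective modules. It satisfies $\tau(fg)=\tau(gf)$ and pairs opposite $\Hom$ spaces perfectly. We rescale it so that $\tau(1_\St)=1$.

For a $\Gamma$-endomorphism $f$ of $\St\otimes Y$, the number $\tau(f)$ is the partial trace of $f$ over $Y$, viewed in $\End_\Gamma(\St)=k$. Indeed, if $1_\St=\sum g\pi g^{-1}$, then one may take $\phi=f\circ(\pi\otimes1)$. In other words, $\tau$ is a modified trace in the sense of \cite{GKP}.

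We compute $\tau$ by lifting to the ring $\cO$ of Witt vectors of $k$. Tilting modules, their homomorphisms and translation functors lift to $G_\cO$ (cf.\ \cite[Ch.\ II.E]{Jan}). Over the fraction field, the lift of a tilting module is a sum of Weyl modules, which we call its \emph{constituents}. The constituent $V(\mu)$ will be labeled by $\mu+\rho$. Coordinates of weights are normalized to have sum zero in $\cO^n$.

Let $\eta$ have norm less than $p$ and entries that are distinct modulo $p$. The Harish-Chandra isomorphism holds over $\cO$, and $\eta$ has trivial stabilizer in $W$ modulo $p$. So the completion of the center at $\eta$ is $\cO[[x_1,\dots,x_n]]/(\sum x_i)$, where $x_i$ acts by $p\nu_i$ on a constituent with label in $W(\eta+p\nu)$. We call the $x_i$ the \emph{coordinates at $\eta$}. Their reductions lie in the completion of $\cZ$ and depend only on $\eta$ modulo $p$. The constituents of $Q(\eta)$ have labels $p\rho+w\eta$, and $x=(x_i)$ acts on them by $pw^{-1}\rho$.

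The first part of the next lemma is a known analogue of Soergel's theorem on endomorphism rings (cf.\ \cite[\S19]{AJS}).

\begin{lemma}\label{L:trace}
For $\eta$ as above, the coordinates at $\eta$ give an isomorphism $C\cong\End_G(Q(\eta))$. Under this isomorphism,
$$\tau(f)=\int D_\eta f,\qquad\text{where }D_\eta=\prod_{i<j}(\eta_i-\eta_j+x_i-x_j).$$
\end{lemma}

\begin{proof}
Let $f$ be a power series over $\cO$. Extend its action on the lift of $Q(\eta)$ by zero to the ambient tensor product with $\St$. The partial trace is a scalar, equal to the full trace divided by $\dim\St=p^\ell$. By Weyl's dimension formula, this scalar is
$$\sum_w\frac{\Delta(p\rho+w\eta)}{p^\ell\Delta(\rho)}f(pw^{-1}\rho)=\frac1{\Delta(p\rho)}\sum_w\sgn(w)\,(D_\eta f)(pw^{-1}\rho).$$
Modulo $p$ it is $\int D_\eta f$. Since $D_\eta$ is a unit, any power series over $k$ that kills $Q(\eta)$ is zero in $C$. So the power series span a subspace of dimension at least $n!$ in $\End_G(Q(\eta))$. The latter has dimension $n!$ by (\ref{E:chQ}), and the lemma follows.
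\end{proof}

\subsection{Homomorphisms}
Put $Q=Q(\xi)$ and $R=Q\otimes V^{(1)}$. The modules $Q$, $R$ and $P''$ lie in $\cC_\la$, and any two of them form an admissible triple with $m=0$.

\begin{lemma}\label{L:edgehom}
We have $\End_{G_1}(Q)=C$ and $\End_{G_1}(P'')=C$. Moreover, $E^0(Q,P'')\cong V\otimes\Hom_G(R,P'')$, and $\Hom_G(R,P'')\cong C/J$ as a $C$-module.
\end{lemma}

\begin{proof}
Projective $G_1T$-modules have filtrations by baby Verma modules and by their duals \cite[II.11.2--11.4]{Jan}. So by (\ref{E:chQ}), the $\nu$-weight space of $E^0(Q(\eta),Q(\eta'))$ has dimension
$$\#\{(\zeta,\zeta')\in W\eta\times W\eta':\zeta+p\nu=\zeta'\}.$$
The weights $w\xi$ are distinct modulo $pX(T)$. It follows that both endomorphism rings have dimension $n!$, and that $E^0(Q,P'')$ has character $(n-1)!\ch V$. This proves everything except the last assertion, and it shows that $\dim\Hom_G(R,P'')=(n-1)!$.

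Use the coordinates at $\xi+pe_n$. The common constituents of $R$ and $P''$ have labels $p\rho+w(\xi+pe_n)$ with $w(n)=1$, and $x_n$ acts on all of them by $p\rho_1$. Hence $x_n$ kills $\Hom_G(R,P'')$. It now suffices to find $G$-homomorphisms $y:R\to P''$ and $y':P''\to R$ such that $yy'$ is a non-zero scalar multiple of $x_n^{n-1}$. For then $y$ has annihilator $J$, and it generates by a dimension count.

We first work with a singular weight. Let $R_1=Q((1-p)e_n)\otimes V^{(1)}$ and $P_1=\St\otimes V$. Their constituents have labels $p\rho+pe_1+(1-p)e_j$ and $p\rho+e_j$, respectively. The only common label is $p\rho+e_1$. So the $\Hom$ modules between their lifts have rank one, with generators $y_1:R_1\to P_1$ and $y_1':P_1\to R_1$.

Modulo $p$, these maps are adjoint to non-zero maps $\St\to R_1\otimes V^*\to\St$, whose composite is $\tau(y_1y_1')$. The Steinberg component of $R_1\otimes V^*$ has the form $\St\otimes E^{(1)}$ \cite[II.10.5]{Jan}, and comparing weights gives $|E|\leq2$. This component is therefore semisimple. It contains $\St$ exactly once, so $\tau(y_1y_1')\neq0$.

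Over $\cO$, the map $y_1y_1'$ acts by a scalar $b$ on the common constituent and by zero on the others. The dimension of that constituent has valuation $\binom{n-1}2=\ell-(n-1)$. Since $p^{-\ell}\tr(y_1y_1')$ is a unit, $b$ has valuation $n-1$.

Now apply the translation functor from the label $p\rho+e_1$ to the regular label
$$p\rho+(\xi_n+p,\xi_1,\dots,\xi_{n-1}),$$
whose alcove contains $p\rho+e_1$ in its closure. The labels of $P_1$ and of $R_1$ are the orbits of $p\rho+e_1$ under the stabilizers of $p\rho$ and of $p\rho+pe_1$ in $W_p$. The labels of $P''$ and of $R$ are the corresponding orbits of the regular label. By \cite[II.7.13]{Jan}, and because tilting modules are determined by their characters, the functor takes $P_1$ to $P''$ and $R_1$ to $R$. It takes the common constituent to the sum of the common constituents.

Let $y$ and $y'$ be the images of $y_1$ and $y_1'$. Then $yy'$ acts by $b$ on the common constituents and by zero on the others. The element $\prod_{j=2}^n(x_n-p\rho_j)$ acts by $p^{n-1}(n-1)!$ and by zero, respectively. The two differ by a unit of $\cO$, and reduction modulo $p$ completes the proof.
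\end{proof}

Theorem \ref{T:main} transfers this information to the finite group.

\begin{proposition}\label{P:bimodule}
We have $\End_\Gamma(P')=C$ and $\End_\Gamma(P'')=C$. On each of $\Hom_\Gamma(P',P'')$ and $\Hom_\Gamma(P'',P')$, the left and right actions of $C$ agree and have annihilator $J$. Both spaces have dimension $(n-1)!$.
\end{proposition}

\begin{proof}
Over $\Gamma$ we have $R=Q\otimes V$. By (\ref{E:chQ}), $Q\otimes V\cong\bigoplus_iQ(\xi+e_i)$ as $G$-modules. The operator $x_j\otimes1$ restricts on $Q(\xi+e_i)$ to the $j$th coordinate at $\xi+e_i$. Indeed, both act by $p(w^{-1}\rho)_j$ on the constituent with label $p\rho+w(\xi+e_i)$.

By Theorem \ref{T:main}(c) and Lemma \ref{L:edgehom},
$$\dim\End_\Gamma(P'')=n!,\qquad\dim\End_\Gamma(R)=n\cdot n!,\qquad\dim\Hom_\Gamma(R,P'')=n!.$$
Lemma \ref{L:trace} now gives $\End_\Gamma(P'')=C$ and $\End_\Gamma(R)=\prod_i\End_G(Q(\xi+e_i))=C^n$.

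Let $y$ generate $\Hom_G(R,P'')$. Composition with $y$ maps $E^0(R,R)=V^*\otimes V\otimes C$ onto $E^0(R,P'')=V^*\otimes V\otimes C/J$. By Lemma \ref{L:flat} and Theorem \ref{T:main}(a), it follows that $\Hom_\Gamma(R,P'')=y\circ\End_\Gamma(R)$.

So $\Hom_\Gamma(Q(\xi+e_i),P'')$ is generated over $C$ by the restriction $y_i$ of $y$. Since $y$ commutes with $\cZ$, we have $x_jy_i=y_ix_j$ for all $j$, and $x_ny_i=0$. Each of these $n$ spaces is thus a quotient of $C/J$. Their dimensions add up to $n!$, so each is isomorphic to $C/J$. Taking $i=n$ gives the assertions about $\Hom_\Gamma(P',P'')$. The opposite space is its dual under $\tau$.
\end{proof}

\subsection{}
For $j<n$ put $a_j=\xi_j-\xi_n\in\mathbb F_p$, and set $\delta_\la=\prod_{j<n}(1-a_j^{-1})$.

\begin{theorem}\label{T:grading}
Let $n\geq4$ and $p\geq3n+3$, and let $\la$ and $\mu$ be $(2n+3)$-isolated weights in the lowest alcove of $SL_n$.
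\begin{itemize}
\item[(a)] The algebra $B_\la$ has no positive grading. Consequently, $kSL_n(\mathbb F_p)$ is not Morita equivalent to a positively graded algebra.
\item[(b)] If $B_\la\cong B_\mu$, then $\delta_\mu=\pm\delta_\la^{\pm1}$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $e'$ and $e''$ be the two idempotents of $B_\la$. By Lemma \ref{L:trace}, the form $\tau$ is given on the two corners by $D'=D_{\xi+e_n}$ and $D''=D_\xi$. Write $D'=D'(0)(1+l'+\cdots)$ with $l'\in C_1$, and define $l''$ in the same way. Then
\begin{equation}\label{E:ratio}
\frac{D'(0)}{D''(0)}=\delta_\la,\qquad l'-l''=\sum_{j<n}\frac{x_j-x_n}{a_j(a_j-1)}.
\end{equation}
There are at least three distinct $a_j$, so the numbers $a_j(a_j-1)$ are not all equal. Hence $l'-l''\notin J$.

Let $\sigma:B_\la\to B_\mu$ be an isomorphism that preserves both idempotents. It induces automorphisms $\sigma'$ and $\sigma''$ of $C$ on the corners. By Proposition \ref{P:bimodule}, these preserve $J$ and agree modulo $J$. The form $\tau\circ\sigma$ is again symmetrizing, so $\tau(\sigma b)=\tau(zb)$ for some central element $z=z'e'+z''e''$. By the same proposition, $z'\equiv z''$ modulo $J$. Thus, for all $f\in C$,
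\begin{equation}\label{E:forms}
\tau(\sigma(fe'))=\int D'z'f,\qquad\tau(\sigma(fe''))=\int D''z''f.
\end{equation}

(a) Suppose that $B_\la$ has a positive grading. After conjugating by a unit, we may assume that $e'$ and $e''$ have degree zero. The grading defines an action of $\mathbb G_m$, which has positive weights on the radical of each corner. By Lemma \ref{L:derivations}(a), $\mathbb G_m$ acts on $C_{\geq1}/C_{\geq2}$ through a non-trivial character. The character is the same for the two corners, since the two actions agree modulo $J$.

We obtain an automorphism $\sigma$ for which $\sigma'$ and $\sigma''$ both have linear part $t\cdot1$, with $t\neq1$. For $f\in C_i$, write
$$\sigma'(f)=t^if+t^{i+1}\partial'f+\cdots,\qquad\sigma''(f)=t^if+t^{i+1}\partial''f+\cdots.$$
Here $\partial'$ and $\partial''$ are derivations of degree $1$, and their difference has image in $J$. Taking $f\in C_\ell$ in (\ref{E:forms}) shows that $z'$ and $z''$ have constant term $t^\ell$. So $z'=t^\ell(1+m'+\cdots)$ and $z''=t^\ell(1+m''+\cdots)$, where $m',m''\in C_1$ and $m'-m''\in J$. For $f\in C_{\ell-1}$, equation (\ref{E:forms}) becomes
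$$(t^{-1}-1)\int l'f+\int\partial'f=\int m'f,$$
and the same holds with double primes.

Now suppose that $Jf=0$. Then $(m'-m'')f=0$, and $(\partial'-\partial'')f=0$ by Lemma \ref{L:derivations}(b). Subtracting the two equations gives $\int(l'-l'')f=0$. The orthogonal complement of the annihilator of $J$ is $J$. Hence $l'-l''\in J$, which is a contradiction.

For a positively graded algebra, the endomorphism algebra of any finitely generated projective module is again positively graded. This gives the second assertion.

(b) After conjugating by a unit, an isomorphism either preserves or interchanges the idempotents. Suppose first that it preserves them, and let $g$ be the linear part of $\sigma'^{-1}\sigma''$. Then $g$ preserves the line $kx_n$ and is the identity on $C_1/kx_n$. It also preserves, up to a scalar, the non-degenerate form on $C_1$ defined by the quadratic relation of $C$. For this form $(x_n,x_n)=(n-1)/n\neq0$. So $g$ is the identity on $x_n^\perp$ and is $\pm1$ on $x_n$.

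Hence $g^2=1$, and $\sigma'$ and $\sigma''$ act on $C_\ell$ by scalars that agree up to sign. Taking $f\in C_\ell$ in (\ref{E:forms}) and using (\ref{E:ratio}), we obtain $\delta_\mu=\pm\delta_\la$. If the idempotents are interchanged, the same argument gives $\delta_\mu^{-1}=\pm\delta_\la$.
\end{proof}

\subsection{Comparison with $G_1T$}
By Section \ref{SS:isolated}, for fixed $n$ and large $p$ the hypothesis of Theorem \ref{T:grading} holds for almost all weights in the lowest alcove. For large $p$, the regular blocks of $G_1T$ carry Koszul gradings \cite[\S18]{AJS}. Part (a) therefore shows that $B_\la$ is not the endomorphism algebra of any projective module in such a block. So the equalities of dimensions in Theorem \ref{T:main}(c) are not induced by an equivalence with $G_1T$-modules.

The regular blocks of $G_1T$ are also obtained by base change from a single category that does not depend on $p$ or on the weight \cite{AJS}. Part (b) shows that the finite group behaves differently. The algebras $B_\la$ all have dimension $2\,n!+2\,(n-1)!$. Each value of $\delta_\la$ is taken by a proportion $O(1/p)$ of the weights, so the number of their isomorphism classes grows at least linearly with $p$. In (\ref{E:main}), this dependence on the weight enters through the tensor product over $\cZ$.

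\end{document}
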